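\documentclass[10pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[]{Minimal Riesz energy on the sphere: \\ the size of the third term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal Riesz $2$-energy of $n$ points on $\mathbb{S}^2$ satisfies
$$ \min \sum_{i \neq j} \frac{1}{|x_i - x_j|^2} - \frac{n^2 \log{n}}{4} - c_* n^2 \asymp n^{3/2},$$
where $c_* = -0.085768\dots$. The constant conjectured by Brauchart--Hardin--Saff is therefore correct, while their conjectured remainder $\cO(1)$ is not. We also find the exact order of the remainder for every Riesz exponent $s>-2$ and for the logarithmic energy. The upper bounds come from a hierarchy of hexagonal grains. The lower bounds combine the recently proved universal optimality of the hexagonal lattice with an estimate for the defects forced by curvature.
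\end{abstract}

\maketitle

\section{Introduction and Results}
For $s>0$, let $\mathcal{E}_s(n)$ be the smallest value of $\sum_{i \neq j} |x_i - x_j|^{-s}$ among $n$ points on the unit sphere $\mathbb{S}^2$; see \cite{boro} for background. The exponent $s=2$ separates long-range from short-range interactions. For this exponent, Brauchart--Hardin--Saff \cite[Conjecture 5]{bhs} predicted
$$ \mathcal{E}_2(n) = \frac{n^2 \log{n}}{4} + c_* n^2 + \cO(1), \qquad c_* = \log\left( \frac{(2\pi)^{3/4} e^{\gamma/2}}{3^{1/4}\, \Gamma(1/3)^{3/2}} \right) = -0.085768\dots,$$
with $\gamma$ denoting Euler's constant. Upper bounds with $0.144\dots$, $0.0598\dots$ and $-0.0769\dots$ in place of $c_*$ were found by Alishahi--Zamani \cite{ali}, de la Torre--Marzo \cite{de} and L\'opez-G\'omez \cite{lo}. Brauchart obtained a lower bound with $-0.1056\dots$ (see \cite{stein}). Steinerberger \cite{stein}, to whom the above form of $c_*$ is due, reached the conjectured constant from above. Using patches of the hexagonal lattice in the manner of Habicht--van der Waerden \cite{habicht}, he constructed points with
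$$ \max_{i} \sum_{j \neq i} \frac{1}{|x_i - x_j|^2} \leq \frac{n \log n}{4} + c_* n + \cO(n^{5/6} \log n).$$

Since then, OpenAI \cite{oai1, oai2} has proved that the hexagonal lattice is universally optimal in the plane. The logarithmic case \cite{oai3} (see also \cite{ms}), combined with the work of B\'etermin--Sandier \cite{bs}, determines the minimal logarithmic energy on $\mathbb{S}^2$ up to $o(n)$. For that energy, Kabra et al.\ \cite{kabra} give a fast construction with a sublinear gap, and Cheng \cite[Appendix B]{cheng} relates the energy excess to the number of non-hexagonal Voronoi cells. As far as we know, the size of what remains after the hexagonal term has not been determined for any exponent. Our first result does this for $s=2$.

\begin{theorem} There are constants $0 < c_1 < c_2$ such that, for all sufficiently large $n$, some set $\{x_1, \dots, x_n\} \subset \mathbb{S}^2$ satisfies
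$$ \max_{1 \leq i \leq n} \sum_{j \neq i} \frac{1}{|x_i - x_j|^2} \leq \frac{n \log{n}}{4} + c_* n + c_2 \sqrt{n},$$
while every set $\{x_1, \dots, x_n\} \subset \mathbb{S}^2$ satisfies
$$ \frac{1}{n} \sum_{i=1}^n \sum_{j \neq i} \frac{1}{|x_i - x_j|^2} \geq \frac{n \log{n}}{4} + c_* n + c_1 \sqrt{n}.$$
\end{theorem}

The same phenomenon occurs for all exponents. Let $\Lambda$ be the hexagonal lattice of covolume one and let $\zeta_{\Lambda}(s)$ be the analytic continuation of $\sum_{k \in \Lambda \setminus 0} |k|^{-s}$. For $-2<s<0$ we define $\mathcal{E}_s(n)$ as a maximum, and $\mathcal{E}_{\log}(n)$ is the minimum for the kernel $-\log|x-y|$. We write $A \asymp B$ if $A/B$ lies between two positive constants.

\begin{theorem} Let $s>-2$ and $s \neq 0, 2$. For all sufficiently large $n$, with constants depending on $s$,
$$ \operatorname{sgn}(s) \left( \mathcal{E}_s(n) - \frac{2^{1-s}}{2-s} n^2 - \frac{\zeta_{\Lambda}(s)}{(4\pi)^{s/2}} n^{1 + s/2} \right) \asymp n^{(1+s)/2}.$$
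Moreover, with $c_{\log} = \zeta_{\Lambda}'(0) + \frac12 \log (4\pi) = -0.0556\dots$,
$$ \mathcal{E}_{\log}(n) - \left( \frac12 - \log 2\right) n^2 + \frac{n \log n}{2} - c_{\log}\, n \asymp \sqrt{n}.$$
One sequence of point sets attains all of these orders simultaneously.
\end{theorem}

This confirms the coefficients conjectured in \cite{bhs, ks}. It also rules out a term $D \log n + \cO(1)$ after the linear term of $\mathcal{E}_{\log}$ (see \cite{bs, bhs}). For the Thomson problem, $s=1$, the remainder has order $n$.

The upper bounds use only classical tools; one step of the construction is probabilistic. The lower bounds use a computer-assisted theorem from the preprint \cite{oai1}, which is stated in \S 7 and not reproved here. We do not know whether the normalized remainders converge.\\

\textbf{Idea behind the proof.} Rescale the sphere to have area $n$ and radius $R \asymp \sqrt{n}$. Both theorems then say that curvature costs an energy of order $R$. That it forces lines of dislocations is familiar from physics \cite{bnt} and from numerics \cite{calef}.
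\begin{enumerate}
\item Two grains whose orientations differ by $\theta$ can be joined at a cost of about $\theta \log(1/\theta)$ per unit length (Read--Shockley \cite{rs}). We pass orientations down a dyadic tree. The boundaries of level $j$ then have length $2^j R$ and angle $4^{-j}$, and their costs sum to $\cO(R)$.
\item The grains are glued by adding plane waves with random coefficients, a relative of the projection argument in \cite{hkl}. The density is then corrected by the heat flow transport of Kim--Milman \cite{km}.
\item Every Riesz kernel is a mixture of Gaussians, as used in \cite{ps}. By universal optimality no Gaussian gains more than about $R^{2/3}$ over the lattice. An argument in the spirit of Theil \cite{theil} shows that steep Gaussians pay for each defect, and subharmonicity shows that the total defect is $\gtrsim R$.
\end{enumerate}

\textbf{Notation.} From now on $S \subset \mathbb{R}^3$ is the sphere about $0$ of area $n$ and radius $R = \sqrt{n/4\pi}$, and $n$ is large. Distances are Euclidean, $\br{z} = 1 + |z|$, and $B(x,t) \subset S$ is the cap of radius $t$. Its area is $\pi t^2$ for $t \leq 2R$. We write $\Lambda = M \mathbb{Z}^2$, where $M$ has columns $a(1,0)$ and $a(1/2, \sqrt{3}/2)$ and $a^2 = 2/\sqrt{3}$. The function
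$$ W_s = \zeta_{\Lambda}(s) + \frac{2\pi (2R)^{2-s}}{2-s}$$
is entire in $s$. The Kronecker limit formula and the Chowla--Selberg formula give $\zeta_{\Lambda}(s) = 2\pi/(s-2) + 4\pi c_* + \pi \log \pi + \cO(s-2)$, as in \cite[\S 3, \S 6]{stein}. Hence
$$ W_2 = \pi \log n + 4 \pi c_*.$$
Let $(K, W)$ stand for $(|z|^{-s}, W_s)$ if $s \neq 0$ and for $(-\log|z|, \partial_s W_s|_{s=0})$ if $s=0$. After rescaling, the statements about the total energy say that the optimal value of $\sum_{x \neq y} K(x-y) - nW$ over $n$ points of $S$ is $\asymp R$ for $s \geq 0$ and $\asymp -R$ for $s<0$.

\section{Description of the Points}

\textbf{Grains.} Subdivide the faces of a circumscribed cube dyadically and project radially onto $S$. At level $j \geq 0$ this gives cells of diameter $\lesssim 2^{-j}R$. The union $\Gamma_j$ of their boundaries lies in $\cO(2^j)$ great circles. Each cell $Q$, with center $b_Q$, receives a linear map $L_Q: \mathbb{R}^3 \to \mathbb{R}^2$ that annihilates $b_Q$ and is an orientation-preserving isometry on $T_{b_Q}S$. At level $0$ the choice is arbitrary. If $Q'$ is a child of a cell $Q$ of level $j$, we set $L_{Q'} = L_Q \circ O$, where $O$ is the smallest rotation taking $b_{Q'}$ to $b_Q$.

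The angle of $O$ is $\theta \lesssim 2^{-j}$. The map $L_{Q'} - L_Q$ has norm at most $\theta$, and its restriction to $T_{b_Q}S$ has norm $1 - \cos \theta$. So its restriction to $T_yS$ is $\cO(4^{-j})$ for all $y \in Q$. Summing a geometric series, we get for every descendant $Q'$ of $Q$
\begin{equation} \label{tree}
\| (L_{Q'} - L_Q)|_{T_yS} \| \lesssim 4^{-j}, \qquad y \in Q'.
\end{equation}
Define
$$ \rho(y) = \min_{j \geq 0} \left( 4^j + \operatorname{dist}(y, \Gamma_j) \right).$$
This function is $1$-Lipschitz and $1 \leq \rho \lesssim R^{2/3}$. Integrating across each of the great circles, we find for fixed $p > 3/2$
\begin{equation} \label{rho}
\int_{B(x,t)} \rho^{-p} \lesssim t \sum_{j \geq 0} 2^j 4^{-j(p-1)} \lesssim t.
\end{equation}

Take a Whitney cover of $S$ by caps $B_m = B(y_m, \rho(y_m)/10)$, each meeting boundedly many others, and a subordinate partition of unity with $|\nabla^k \chi_m| \lesssim \rho^{-k}$. If $\rho(y_m) \geq 2$, let $j$ be maximal with $4^j \leq \rho(y_m)/2$. Then $B_m$ misses $\Gamma_j$, so it lies in one cell $Q$ of level $j$, and we put $u_m = M^{-1} L_Q$. If $\rho(y_m)<2$, we put $u_m = 0$. On $B_m$, the map $M du_m$ is within $\cO(1/\rho)$ of an orientation-preserving isometry, and
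\begin{equation} \label{charts}
|\nabla^k u_m| \lesssim \rho^{-k} \text{ on } B_m \quad (k \geq 2), \qquad |\nabla(u_m - u_l)| \lesssim \rho^{-1} \text{ on } B_m \cap B_l.
\end{equation}
Indeed, $|\nabla^2 u_m| \lesssim 2^{-j}/R$ and $|\nabla^k u_m| \lesssim R^{1-k}$, while $4^j \asymp \rho$ and $R \gtrsim \rho^{3/2}$. The second bound is \eqref{tree}, because the cells of overlapping caps are nested.\\

\textbf{Gluing.} Let $\xi_m$ be independent and uniformly distributed in the complex unit disk. With $u_m = (u_m^1, u_m^2)$, set
$$ \Psi^l = \sum_m \xi_m \chi_m e^{2\pi i u_m^l} \quad (l = 1,2), \qquad r_0 = 1 + c \rho \min(|\Psi^1|, |\Psi^2|).$$
By \eqref{charts}, $|\nabla^k (\Psi^l e^{-2\pi i u_m^l})| \lesssim \rho^{-k}$ on $B_m$. In particular $r_0$ is $1$-Lipschitz if $c \in (0,1)$ is a small constant. On $\{r_0 \geq 2\}$ define
$$ u = \frac{1}{2\pi} (\arg \Psi^1, \arg \Psi^2) \in \mathbb{R}^2/\mathbb{Z}^2.$$
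The same bound gives $|\nabla^k(u - u_m)| \lesssim r_0^{-k}$ on $B_m \cap \{r_0 \geq 2\}$ for $k \geq 1$.

At each point some $\chi_m$ is $\gtrsim 1$, so $\mathbb{P}(|\Psi^l(y)| < t) \lesssim t^2$. It follows that $\mathbb{E}\, r_0^{-5/3} \lesssim \rho^{-5/3}$ and $\mathbb{E}\, r_0^{-3} \lesssim \rho^{-2}$. By Markov's inequality, the event that one of
$$ \int_{B_m} r_0^{-5/3} \leq C \int_{B_m} \rho^{-5/3}, \qquad \int_{B_m} r_0^{-3} \leq C$$
fails has probability $\cO(1/C)$. It shares variables $\xi_l$ with only boundedly many of the other events. By the Lov\'asz Local Lemma \cite{as}, for a large constant $C$ there is a choice of the $\xi_m$ for which none of the events occurs. We fix such a choice.

For $t \geq 1$, the cap $B(x,t)$ meets $\cO(t)$ of the $B_m$. This is clear if $t \leq \rho(x)/10$, and otherwise it follows from \eqref{rho} with $p=2$. Thus $\int_S r_0^{-5/3} \lesssim R$ and $\int_{B(x,t)} r_0^{-3} \lesssim t$. Put $r = \min(r_0, R^{4/7})$ and $\varepsilon = 1/r$. By H\"older's inequality,
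\begin{equation} \label{eps}
\int_S \varepsilon^{7/4} \lesssim R, \qquad \varepsilon_t(x) := \frac{1}{t^2} \int_{B(x,t)} \varepsilon \lesssim t^{-1/3} \quad (t \geq 1).
\end{equation}
In particular $\{r \leq C\}$ has area $\cO(R)$ for each fixed $C$.

One more parameter will let us obtain exactly $n$ points. Fix a large level $j_0$ and then a large constant $r_1$. Let $\Pi = M^{-1} L_Q$ on each cell $Q$ of level $j_0$. This function is smooth on $\{r \geq r_1\}$, and there we replace $u$ by $u + \lambda \Pi$ with $|\lambda| \leq R^{-4/7}$. Uniformly in $\lambda$, on $\{r \geq r_1\}$,
\begin{equation} \label{u}
M du = \text{orientation-preserving isometry} + \cO(\varepsilon), \qquad |\nabla^k u| \lesssim \varepsilon^k \quad (k \geq 2).
\end{equation}
By \eqref{tree}, $d\Pi$ is close to $du$, so $\partial_{\lambda} \det du \geq 1$. At $\lambda = 0$,
$$ \int_{r \geq r_1} \det du = n + \cO\left( R + \int_S r_0^{-1} \right) = n + \cO(R^{2 - 3/5}).$$
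Since $3/5 > 4/7$, we can give this integral any prescribed value $n + \cO(R)$ by choosing $\lambda$.\\

\textbf{The points.} A \emph{crystal point} is an $x$ with $r(x) \geq 2r_1$ and $u(x) = 0$. By \eqref{u}, the lift of $u$ to $B(x, r(x)/2)$ that vanishes at $x$ is bi-Lipschitz. Its inverse $\phi_x$, viewed as a map into $\mathbb{R}^3$, satisfies
\begin{equation} \label{phi}
\phi_x(0) = x, \qquad |D^2 \phi_x(h)| \lesssim \varepsilon(x)^2 + R^{-1} \quad \text{for } |h| \leq r(x)/10.
\end{equation}
Fix an even smooth $\omega_1 \geq 0$, supported in $[-1,1]$, whose integer translates sum to $1$. Let $\omega = \omega_1 \otimes \omega_1$, and let $\nu_x$ be the density of the push-forward of $\omega(h) dh$ under $\phi_x$. It is a probability density supported in $B(x,3)$. The sum of the $\nu_x$ is at most $1_{r \geq r_1} \det du$, with equality on $\{r \geq 2r_1 + 3\}$. So the number of crystal points is $\int_{r \geq r_1} \det du + \cO(R)$. Their mutual distances are at least $1$.

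Next take a maximal $1$-separated subset of $\{r \leq 2r_1 + 3\}$. Move each of its points by at most $1/4$, to distance at least $1/4$ from the crystal points. These are $\cO(R)$ \emph{filler points}. Choose $\lambda$ so that the total number of points lies in $[n - CR, n]$. The missing points are placed as further filler points on $\Gamma_0$, where $r \leq 2$. As $\Gamma_0$ has length $\asymp R$, this can be done with all distances remaining $\gtrsim 1$. For a filler point $x$, let $\nu_x$ be a fixed smooth radial probability density, supported in $B(x,3)$ and bounded below on $B(x,2)$.\\

\textbf{Properties.} We have obtained a set $X$ of exactly $n$ points with mutual distances $\gtrsim 1$, and every cap of radius $3$ meets $X$. Filler points have $r \lesssim 1$. The density $J = \sum_{x \in X} \nu_x$ equals $\det du$ on $\{r \geq 2r_1 + 7\}$. Therefore
\begin{equation} \label{J}
J \asymp 1, \qquad \int_S J = n, \qquad |\nabla^k (J - 1)| \lesssim \varepsilon^{k+1} \quad (0 \leq k \leq 3).
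\end{equation}

\section{The Main Lemma}
The density $J$ is not constant, so we deform $X$. Let $H \asymp 1$ be a smooth function on $S$ with mean $1$, and let $\beta > 0$ be a weight. We call $(H, \beta)$ \emph{admissible} if
$$ \varepsilon^2 + R^{-1} \lesssim \beta \lesssim 1, \qquad \beta(y) \lesssim \br{x-y}^4 \beta(x), \qquad \frac{1}{t^2} \int_{B(x,t)} |H-1| \lesssim t^{-1/4} \quad (t \geq 1),$$
and if, at every $x \in S$,
$$ |H - J| + \sum_{k=1}^3 |\nabla^k H| + \left( \int_S \frac{|H(y) - 1|}{\br{x-y}^2} dy \right)^2 + \int_S \frac{|H(y) - H(x)|}{\br{x-y}^3} dy \lesssim \beta(x).$$
The constants in Lemmas 1--3 depend on $(H, \beta)$ only through the constants in this definition.

The basic example is $H = J$. Put $\eta(x) = \int_S \varepsilon(y) \br{x-y}^{-2} dy$. Then $\varepsilon \lesssim \eta \lesssim \sum_t \varepsilon_t \lesssim 1$, where $t$ runs through $1, 2, 4, \dots$. By \eqref{eps} and H\"older's inequality,
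\begin{equation} \label{epst}
\varepsilon_t(x)^2 \lesssim t^{-1/12} \cdot \frac{1}{t^2} \int_{B(x,t)} \varepsilon^{7/4}.
\end{equation}
Thus $\int_S \varepsilon_t^2 \lesssim t^{-1/12} R$, and summing over $t$ gives $\int_S \eta^2 \lesssim R$. We also have $|J(y) - J(x)| \lesssim \varepsilon(x) \varepsilon(y) |x-y|$. For $|x-y| \leq r(x)/2$ this follows from the gradient bound in \eqref{J}, and otherwise from $|J-1| \lesssim \varepsilon$ and $r(x) + r(y) \leq 5|x-y|$. Altogether,
\begin{equation} \label{basic}
(J, \beta) \text{ is admissible for } \beta = \eta^2 + R^{-1}, \qquad \text{and} \qquad \sum_{x \in X} \beta(x) \lesssim R.
\end{equation}

\begin{lemma} Let $(H, \beta)$ be admissible. There is a uniformly bi-Lipschitz diffeomorphism $T: S \to S$ with Jacobian $H$ such that $dT$ has singular values $1 + \cO(\sqrt{\beta})$, the Hessian of $T: S \to \mathbb{R}^3$ is $\cO(\beta)$, and
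\begin{equation} \label{dist}
|Tx - Ty| = |x-y| \left(1 + \cO(\br{x-y}^{-1/4}) \right).
\end{equation}
\end{lemma}
\begin{proof}
Let $H_{\tau} = e^{\tau \Delta} H \asymp 1$ and let $T_{\tau}$ be the flow of $V_{\tau} = -\nabla \log H_{\tau}$. Since $\partial_{\tau} H_{\tau} + \operatorname{div}(H_{\tau} V_{\tau}) = 0$, the Jacobian of $T_{\tau}$ is $H/(H_{\tau} \circ T_{\tau})$. As $H_\tau \to 1$ exponentially fast, $T = \lim T_{\tau}$ exists, is smooth and has Jacobian $H$.

Extend functions from $S$ homogeneously of degree $0$, write $D$ for derivatives in $\mathbb{R}^3$, and put $t = \sqrt{\tau}$. The heat kernel satisfies the standard bounds
$$ |D_x^k p_{\tau}(x,y)| \lesssim t^{-2-k} (1 + |x-y|/t)^{-10}$$
for $1 \leq k \leq 3$ and all $\tau$, and for $k = 0$ and $\tau \leq R^2$. They are uniform in $R$ by scaling. For $\tau \leq 1$ we use that infinitesimal rotations commute with $e^{\tau \Delta}$, which gives $|D^k V_{\tau}| \lesssim \beta$ for $k \leq 2$. For $\tau \geq 1$ we differentiate the kernel and get, for $k \leq 2$ and any constant $h$,
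\begin{equation} \label{V}
|D^k V_{\tau}(x)| \lesssim t^{-3-k} \int_S |H(y) - h| \, (1 + |x-y|/t)^{-10} dy.
\end{equation}
With $h=1$ this yields $|V_{\tau}| \lesssim t^{-5/4}$ and $|DV_{\tau}| \lesssim t^{-9/4}$. Hence $|T_{\tau} x - x| \lesssim \br{t}^{3/4}$, and the right-hand side of \eqref{V} also bounds $|D^k V_{\tau}(T_{\tau}x)|$. For $k=1,2$ we have
$$\int_1^{\infty} t^{-3-k} (1 + d/t)^{-10} \, t \, dt \lesssim \br{d}^{-1-k}.$$
Taking $h = 1$ for $k=1$ and $h = H(x)$ for $k=2$, admissibility gives
$$ \int_0^{\infty} |DV_{\tau}(T_{\tau}x)| \, d\tau \lesssim \sqrt{\beta(x)}, \qquad \int_0^{\infty} |D^2V_{\tau}(T_{\tau}x)| \, d\tau \lesssim \beta(x).$$
Let $y', y''$ be the first two derivatives of $T_{\tau}$ along a unit speed geodesic through $x$. They satisfy $\partial_{\tau} y' = DV y'$ and $\partial_{\tau} y'' = DV y'' + D^2V(y',y')$, and initially $|y'| = 1$ and $|y''| = 1/R$. Gronwall's inequality gives $|y'| = \exp(\cO(\sqrt{\beta}))$ and $|y''| \lesssim \beta$.

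Finally, let $d = |x-y| \geq 1$. Up to time $d^2$ both points move by $\cO(d^{3/4})$. Afterwards their distance changes by a factor $1 + \cO(d^{-1/4})$, because $|DV_{\tau}| \lesssim t^{-9/4}$. This proves \eqref{dist}.
\end{proof}

For a crystal point $x$, put $\psi_x = T \circ \phi_x$ and $A_x = D\psi_x(0)$. By \eqref{phi} and Lemma 1,
\begin{equation} \label{psi}
|D^2 \psi_x(h)| \lesssim \beta(x) \br{h}^4 \qquad \text{for } |h| \leq r(x)/10.
\end{equation}
The singular values of $A_x M^{-1}$ are $\asymp 1$ and equal to $1 + \cO(\sqrt{\beta(x)})$. Their product is $H(x)/\det du(x) = 1 + \cO(\beta(x))$.

\section{Short-range contributions: the near field}
Let $\varphi$ be a radial Schwartz function on $\mathbb{R}^3$ such that $\widehat{\varphi} = 1$ near $0$ and $\widehat{\varphi}$ is supported in $\{|\xi| \leq \kappa\}$. The constant $\kappa < 1$ is fixed in \S 5. Let $\chi$ be a radial bump function equal to $1$ near $0$, and split
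$$ K = K_0 + K_1, \qquad K_1 = ((1 - \chi) K) * \varphi.$$
Then $|D^j K_1(z)| \lesssim \br{z}^{-s-j}$ for $j \geq 1$. All moments of $\varphi$ of positive order vanish, so $K_0$ and its derivatives decay faster than any power. We claim that, with integrals over $\mathbb{R}^2$,
\begin{equation} \label{W}
W = \sum_{k \in \Lambda \setminus 0} K_0(k) - K_1(0) + \int_{|z| \leq 2R} K_1 - \int_{|z| > 2R} K_0.
\end{equation}
For $s>2$, Poisson summation gives $\sum_{\Lambda} K_1 = \int_{\mathbb{R}^2} K_1$, since nonzero dual vectors have length at least $a > \kappa$. The right-hand side is then $\zeta_{\Lambda}(s) - \int_{|z| > 2R} |z|^{-s} = W_s$. For the kernels $|z|^{-s}$ both sides are entire in $s$, and differentiating at $s=0$ gives the logarithmic case. Note that the last term of \eqref{W} is $\cO(1/R)$, and that the term before it equals $\int_S K_1(x-y) dy$ for every $x \in S$.

\begin{lemma} For every $x \in X$,
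$$ \sum_{y \in X \setminus \{x\}} K_0(Tx - Ty) = \sum_{k \in \Lambda \setminus 0} K_0(k) + \cO(\beta(x)).$$
\end{lemma}
\begin{proof}
If $r(x) \lesssim 1$, then $\beta(x) \gtrsim 1$ and both sums are bounded. Otherwise, the points $\phi_x(k)$ with $k \in \mathbb{Z}^2$ and $|k| \leq r(x)/10$ belong to $X$. All other points are at distance $\gtrsim r(x)$ and contribute $\cO(r(x)^{-2})$. By \eqref{psi}, $|\psi_x(k) - Tx| = |A_x k| + \cO(\beta(x) |k|^6)$, and both lengths are $\asymp |k|$. So the sum equals
$$ \sum_{k \in \Lambda \setminus 0} K_0\big(\sqrt{k \cdot Gk}\big) + \cO(\beta(x)), \qquad G = (A_x M^{-1})^{\top} A_x M^{-1},$$
where we identify $K_0$ with its radial profile. This is a smooth function of $G$. By the sixfold symmetry of $\Lambda$, its differential at the identity is a multiple of the trace. It remains to note that $G - I = \cO(\sqrt{\beta})$ and $\operatorname{tr}(G - I) = \det G - 1 + \cO(\beta) = \cO(\beta)$.
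\end{proof}

\section{Long-range contributions: the far field}
Let $C_A$ be a bound for all $\|A_x\|$ and fix $\kappa<1$ with $\kappa C_A \leq 1/4$. We call $F: \mathbb{R}^3 \to \mathbb{R}$ \emph{band-limited} if it has polynomial growth and its Fourier transform is supported in $\{|\xi| \leq \kappa\}$. For such functions we have a version of the Euler--Maclaurin formula.

\begin{lemma} There are $\mathbb{R}^3$-valued measures $w_x$ on $\mathbb{R}^3$, with $\int \br{z}^N d|w_x| \lesssim_N \beta(x)$ for all $N$, such that every band-limited $F$ satisfies
$$ \sum_{x \in X} F(Tx) - \int_S F(Ty) J(y) \, dy = \sum_{x \in X} \int DF(Tx + z) \cdot dw_x(z).$$
\end{lemma}
\begin{proof}
Call a functional of $F$ an \emph{error at $x$} if it has the form of a single summand on the right. The left-hand side is the sum over $x$ of $F(Tx) - \int (F \circ T) \nu_x$. If $x$ is a filler point, then $\beta(x) \gtrsim 1$, and this is an error at $x$ by the fundamental theorem of calculus. If $x$ is a crystal point, \eqref{psi} shows that it differs by an error at $x$ from
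$$ F(p) - \int F(p + Ah) \omega(h) dh, \qquad p = Tx, \quad A = A_x.$$
Since $1 - \widehat{\omega}_1$ has a double zero at the origin, we can write
$$ 1 - \widehat{\omega}(\theta) = (1 - \widehat{\omega}_1(\theta_1)) + \widehat{\omega}_1(\theta_1)(1 - \widehat{\omega}_1(\theta_2)) = \sum_{l=1}^2 (e^{2\pi i \theta_l} - 1) \, \theta_l \, m_l(\theta)$$
with $m_l$ smooth on $(-1,1)^2$. Substitute $\theta = A^{\top} \xi$ and cut off smoothly between $|\xi| = \kappa$ and $|\xi| = 2\kappa$. We obtain
$$ F(p) - \int F(p + Ah) \omega(h) dh = \sum_{l=1}^2 \big( G_l(A, p + Ae_l) - G_l(A,p) \big),$$
where $G_l(A,p) = \int DF(p+z) \cdot \Xi_l(A,z) dz$ and the Schwartz functions $\Xi_l(A, \cdot)$ depend smoothly on $A$.

Suppose that $x' = \phi_x(e_l)$ is again a crystal point. Then $\psi_{x'} = \psi_x(\cdot + e_l)$, so $Tx' = Tx + A_x e_l + \cO(\beta(x))$ and $A_{x'} = A_x + \cO(\beta(x))$. Hence $G_l(A_x, Tx + A_x e_l) - G_l(A_{x'}, Tx')$ is an error at $x$. The map $x \mapsto x'$ is injective, so the sum over $x$ telescopes. The unmatched terms belong to points with $r \leq 2r_1 + 3$. There $\beta \gtrsim 1$, so these terms are errors themselves.
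\end{proof}

\section{Finishing the upper bounds}

\subsection{The total energy} We use the pair \eqref{basic}, so that $\int F(Ty) J(y) dy = \int_S F$. In this subsection we rename $Tx$ as $x$ and write $\beta_x$ for its weight. A last small displacement will remove the dipole moments $w_x(\mathbb{R}^3)$, which lets us reach all $s>-2$.

Let $d_x$ be the component of $w_x(\mathbb{R}^3)$ tangent to $S$ at $x$. With $N = |s| + 6$, put
$$ [F]_x = \sup_z \, \br{z}^{-N} \left( R^{-1} |DF| + |D^2F| + |D^3F| \right)(x+z).$$
If $F$ is band-limited, then so is
$$ \widetilde{F}(y) = F(y) - \frac{|y|^2 - R^2}{2R^2} \, y \cdot DF(y).$$
On $S$ we have $\widetilde{F} = F$, and $D\widetilde{F}$ is the tangential part of $DF$. Also $|D^2 \widetilde{F}(x+z)| \lesssim \br{z}^{N+3} [F]_x$. Lemma 3 for $\widetilde{F}$ therefore gives
$$ \sum_x F(x) - \int_S F = \sum_x d_x \cdot DF(x) + \cO\Big( \sum_x \beta_x [F]_x \Big).$$
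For a large constant $t_0$, define
$$ v(x) = \sum_y \pi_y(x) d_y, \qquad \pi_y(x) = \frac{(t_0 - |x-y|)_+}{\sum_{x'} (t_0 - |x'-y|)_+},$$
and let $x^*$ be the radial projection of $x - v(x)$ onto $S$. The denominators are $\asymp t_0^3$, so $v$ is $\cO(1/t_0)$-Lipschitz. We fix $t_0$ so that it is $1/2$-Lipschitz. Then $|v(x)| \lesssim \beta_x$. As the $d_y$ are tangent vectors, $x^* = x - v(x) + \cO(\beta_x/R)$, and so $|x^* - y^*| \asymp |x-y|$. Since $\sum_x \pi_y(x) = 1$,
$$\sum_x v(x) \cdot DF(x) = \sum_y d_y \cdot DF(y) + \cO\Big(\sum_y \beta_y [F]_y\Big).$$
Let $\mu$ be $\sum_x \delta_{x^*}$ minus area measure. By Taylor's formula the dipoles cancel, and
$$ \left| \int F d\mu \right| \lesssim \sum_x \beta_x [F]_x.$$
We apply this in each variable of $K_1(x-y)$ and use that $R^{-1} \lesssim \br{x-y}^{-1}$ on $S$. Because $s + 4 > 2$,
$$ \left| \iint K_1(x-y) \, d\mu \, d\mu \right| \lesssim \sum_{x,y} \frac{\beta_x \beta_y}{\br{x-y}^{s+4}} \lesssim \sum_x \beta_x \lesssim R.$$
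Expanding the left-hand side gives
$$ \sum_{x \neq y} K_1(x^* - y^*) = n \int_{|z| \leq 2R} K_1 - n K_1(0) + \cO(R).$$
The displacement changes the $K_0$-energy by $\cO(\sum \beta_x) = \cO(R)$. Lemma 2 and \eqref{W} now show that $\sum_{x \neq y} K(x^* - y^*) = nW + \cO(R)$. The points $x^*$ do not depend on $s$. This proves the upper bounds in Theorem 2.

\subsection{The largest potential} Now let $s=2$. We delete a set $Y$ of $m \asymp R$ points near the defects, and we return most of their mass in a very diffuse form. Two large constants $r_2$ and $b$ are chosen at the end. Implied constants do not depend on them, $C'$ may depend on $r_2$, and $C''$ may depend on both.\\

\emph{The deleted points.} Let $Y_0 \subset X$ be maximal such that distinct $y, y' \in Y_0$ satisfy $|y - y'| \geq \max(r(y), r(y'))^{7/8}/10$. The caps $B(y, r(y)^{7/8}/20)$ are disjoint, the caps $B(y, r(y)^{7/8}/9 + 3)$ cover $S$, and the integral of $\varepsilon^{7/4}$ over any of these caps is $\asymp 1$. Put
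$$G_0(x) = \sum_{y \in Y_0} \br{x-y}^{-2-1/50}.$$
For $t \geq r(x)$, \eqref{epst} gives
$$\varepsilon_t(x)^2 \lesssim t^{-2-1/12} \, \#(Y_0 \cap B(x,Ct)) \lesssim t^{1/50 - 1/12} G_0(x).$$
For $t \leq r(x)$ we have $\varepsilon_t(x) \lesssim \varepsilon_{r(x)}(x)$. Summing over dyadic $t$ gives $\eta^2 \lesssim r^{-1/50} G_0$. Since $r(x) \leq r(z) \br{x-z}$, it follows that
\begin{equation} \label{G0}
\int_S \frac{\eta(z)^2}{\br{x-z}^3} dz \lesssim r(x)^{-1/50} G_0(x).
\end{equation}

Let $Y$ contain $Y_0$ and all $x \in X$ with $r(x) \leq r_2$. By \eqref{eps}, these are at most $C'R$ points. If $n'$ is the number of points we wish to end up with, we run the construction with $n = n' + m$ and $m = \lceil C' \sqrt{n'} \rceil$. We then enlarge $Y$ to exactly $m$ points, using points from a $(\sqrt{R}/C')$-separated subset of $X$. Again by \eqref{eps},
\begin{equation} \label{Y}
\#(Y \cap B(x,t)) \leq C' t^{5/3} \qquad (t \geq 1).
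\end{equation}

\emph{The returned mass.} For $b \geq 1$ define
$$ \ell(t) = \log \sqrt{1+t^2}, \qquad \vartheta(t) = \frac{b}{b + \ell(t)}, \qquad p(t) = -\frac{\vartheta'(t)}{2\pi t} = \frac{\vartheta(t)^2}{2\pi b (1+t^2)}.$$
The integral of $p(|\cdot - y|)$ over $B(y,t)$ is $1 - \vartheta(t) = \ell(t) \vartheta(t)/b$. Uniformly in $b$ we have $\vartheta(t') \leq \vartheta(t)(1 + |\ell(t) - \ell(t')|)$ and $\vartheta \geq 1/(1 + \ell)$. In particular
\begin{equation} \label{small}
b^{-1}(1 + \ell(t)) \br{t}^{-9/4} \lesssim p(t).
\end{equation}
With $d = |x-y|$, we claim that
\begin{equation} \label{conv}
\int_S \frac{p(|z-y|)}{\br{x-z}^{9/4}} dz \lesssim p(d), \qquad \int_S \frac{p(|z-y|)}{\br{x-z}^{2}} dz = \frac{1 - \vartheta(d)^2}{\br{d}^2} + \cO(p(d)).
\end{equation}
For $d \leq 2$ all terms are $\cO(1/b)$. Let $d > 2$ and consider the second integral. On $B(y,d/2)$ we use $\br{x-z}^{-2} = d^{-2} + \cO(\br{z-y} d^{-3})$ and get $(1 - \vartheta(d)) d^{-2} + \cO(p(d))$. On $B(x,d/2)$ we use $p(|z-y|) = p(d)(1 + \cO(|x-z|/d))$ and get
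$$ 2\pi p(d) \ell(d) + \cO(p(d)) = \frac{\vartheta(d)(1 - \vartheta(d))}{1+d^2} + \cO(p(d)).$$
The rest of $S$ contributes $\cO(p(d))$. Adding up and using \eqref{small} proves the second claim. The same splitting proves the first.

Let $P(x) = \sum_{y \in Y} p(|x-y|)$, whose mean is $\overline{P} = (1 - \vartheta(2R)) m/n \leq C'/R$. Set
$$ H = J - P + \overline{P}, \qquad \beta = \eta^2 + P + \overline{P} + R^{-1}.$$
This pair is admissible with absolute constants once $b \geq C'$ and $R \geq C''$. Indeed, $|\nabla^k P| \lesssim P$ and $P(y) \lesssim \br{x-y}^3 P(x)$. By \eqref{Y}, $P \leq C'/b$ and $t^{-2} \int_{B(x,t)} P \leq C' t^{-1/4}/b$. By \eqref{conv}, $\int P(z) \br{x-z}^{-3} dz \lesssim P(x)$. Also $(\overline{P} \log R)^2 \leq 1/R$. Finally, by \eqref{conv}, Cauchy--Schwarz and \eqref{Y},
$$ \left( \int_S \frac{P(z) \, dz}{\br{x-z}^2} \right)^2 \lesssim \Bigg( \sum_{y \in Y} \frac{(1 + \ell) \vartheta}{b \br{x-y}^2} \Bigg)^2 \lesssim P(x) \sum_{y \in Y} \frac{(1+\ell)^2}{b \br{x-y}^2} \lesssim P(x).$$
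Here and below, $\ell$ and $\vartheta$ are evaluated at $|x-y|$.\\

\emph{The potential.} Let $T$ be the map of Lemma 1 for this pair and let $x \in X \setminus Y$. Apply Lemma 2, Lemma 3 with $F = K_1(Tx - \cdot)$, and \eqref{W}. Since $J = H + P - \overline{P}$ and $T$ has Jacobian $H$,
$$ \sum_{z \in X \setminus \{x\}} \frac{1}{|Tx - Tz|^2} = W + \int_S K_1(Tx - Tz) (P(z) - \overline{P}) dz + \cO\left( \int_S \frac{\beta(z) \, dz}{\br{x-z}^3} \right).$$
By \eqref{G0} and \eqref{conv}, the error is $\cO(r_2^{-1/50} G_0(x) + P(x) + C'/R)$. By \eqref{dist}, $K_1(Tx - Tz) = \br{x-z}^{-2} + \cO(\br{x-z}^{-9/4})$. Hence \eqref{small} and \eqref{conv} give
$$ \int_S K_1(Tx - Tz) P(z) dz = \sum_{y \in Y} \frac{1 - \vartheta^2}{|Tx - Ty|^2} + \cO(P(x)).$$
Since $W = 2\pi \log R + \cO(1)$ and $\vartheta(2R) \log R \leq b$, we also have
$$\overline{P} \int_S K_1(Tx - Tz) dz = \overline{P}\,(2\pi \log R + \cO(1)) \geq \frac{m}{n} W - \frac{C''}{R}.$$
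Now delete $Y$. With $G(x) = \sum_{y \in Y} \vartheta^2 |Tx - Ty|^{-2}$, we find
$$ \sum_{z \in X \setminus Y, \, z \neq x} \frac{1}{|Tx - Tz|^2} \leq \frac{n'}{n} W - G(x) + C r_2^{-1/50} G_0(x) + C P(x) + \frac{C''}{R}.$$
We have $G \gtrsim G_0$ and $G \gtrsim bP$. So if first $r_2$ and then $b$ are chosen large, the three middle terms have a negative sum. Passing to the unit sphere multiplies the potential by $R^2 = n/4\pi$. Each of the $n'$ points of $T(X \setminus Y)$ then has potential at most
$$ \frac{n' \log n}{4} + c_* n' + C'' R = \frac{n' \log n'}{4} + c_* n' + \cO(\sqrt{n'}).$$
This is the upper bound in Theorem 1.

\section{The lower bound}
Now $X \subset S$ is an arbitrary set of $n$ points. Put $g_{\alpha}(z) = e^{-\pi \alpha |z|^2}$ and
$$ E_{\alpha} = \sum_{x \neq y} g_{\alpha}(x-y), \qquad \Theta(\alpha) = \sum_{k \in \Lambda} g_{\alpha}(k) = \alpha^{-1} \Theta(1/\alpha).$$
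We use the following result, for which a Lean formalization is reported in \cite{oai1}.

\begin{thm}[OpenAI {\cite[Theorem 1.2]{oai1}}] For each $\alpha > 0$ there is a real radial Schwartz function $f$ on $\mathbb{R}^2$ with $f \leq g_{\alpha}$ and $\widehat{f} \geq 0$, such that $f = g_{\alpha}$ on $\Lambda \setminus 0$ and $\widehat{f} = 0$ on $\Lambda^* \setminus 0$.
\end{thm}

By Poisson summation, $\widehat{f}(0) - f(0) = \Theta(\alpha) - 1$. We move the resulting linear programming bound \cite{cdc, ck} to the sphere in a way that needs no estimates on $f$.

\begin{lemma} Suppose that $\cO(n)$ pairs in $X$ have distance at most $1$. Then, for all $\alpha>0$,
$$E_{\alpha} \geq n(\Theta(\alpha) - 1) - C (1 + \alpha^{-2}) R^{2/3}.$$
\end{lemma}
\begin{proof}
Write $g = g_{\alpha}$ and $L = R^{2/3}$. Let $\Phi$ be Lambert's equal-area azimuthal projection about the north pole. Let $w \geq 0$ be smooth and supported in $\{|z| \leq L\}$, with $\int w^2 = 1$ and $\int |\nabla w|^2 \lesssim L^{-2}$. For a uniformly random rotation $O$, put
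$$ z_x = \Phi(Ox), \qquad \nu = \sum_{x \in X} w(z_x) \delta_{z_x} - w(z) dz, \qquad I(f) = \iint w(z) w(z') f(z-z').$$
Each $z_x$ is uniformly distributed on a disk of area $n$. Taking expectations in $\iint f(z-z') d\nu d\nu \geq 0$ and using $f \leq g$, we get
$$ \sum_{x \neq y} \widetilde{g}(x,y) \geq n (I(f) - f(0)), \qquad \widetilde{g}(x,y) = n \, \mathbb{E}\big[ w(z_x) w(z_y) g(z_x - z_y) \big].$$
Since $g - f \geq 0$, Cauchy--Schwarz gives $I(g-f) \leq \widehat{g}(0) - \widehat{f}(0)$. Also
$$\widehat{g}(0) - I(g) = \frac12 \iint g(z-z') (w(z) - w(z'))^2 \lesssim \alpha^{-2} L^{-2}.$$
Hence $I(f) - f(0) \geq \Theta(\alpha) - 1 - C \alpha^{-2} R^{-4/3}$.

It remains to compare $\widetilde{g}$ with $g$. Let $d = |x-y|$. If $d > 2L$, then $\widetilde{g}(x,y) = 0$. Otherwise $\widetilde{g}(x,y) \leq n \mathbb{E}[ w(z_x)^2 g(z_x - z_y)]$ by symmetry. Given $Ox$, the direction from $Ox$ to $Oy$ is uniformly distributed. Within distance $3L$ of the pole, the Hessian of $\Phi$ is $\cO(L/R^2)$, and $d\Phi$ has singular values $\lambda^{\pm 1}$ with $\lambda = 1 + \cO(L^2/R^2)$. The mean of $|d\Phi(v)|^2$ over unit vectors $v$ is $(\lambda^2 + \lambda^{-2})/2 = 1 + \cO(L^4/R^4)$. Therefore $|z_x - z_y|^2 = d^2(1 + \xi)$, where $\xi = \cO(R^{-2/3})$ has conditional mean $\cO(\br{d} R^{-4/3})$. A second-order expansion in $\xi$ gives
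$$ \widetilde{g}(x,y) \leq g(x-y) + C R^{-4/3} \br{d} \, g_{\alpha/2}(x-y).$$
Partition $S$ into cells of diameter at most $1$ and area $\asymp 1$. The squares of the occupation numbers sum to $\cO(n)$, so $\cO(t^2 n)$ pairs have distance at most $t$, for every $t \geq 1$. The errors therefore sum to $\cO(n R^{-4/3} (1 + \alpha^{-3/2}))$.
\end{proof}

\subsection{Defects} Put $\sigma(z) = |z|^2/a^2$, which is an integer on $\Lambda$. Let $\delta \ll \delta_1 \ll 1$ be constants. A pair is \emph{short} if $\sigma(x-y) < 1 - \delta$. A point of $X$ is \emph{crowded} if it is within distance $10$ of a member of a short pair. A point $x$ is \emph{regular} if it is not crowded and has six \emph{neighbors} $y_1, \dots, y_6 \in X$ within $\delta_1$ of the vertices of a regular hexagon in the tangent plane, with center $x$ and circumradius $a$. All other points are then at distance at least $3a/2$ from $x$, so the Voronoi cell $V_x$ is determined by the neighbors.

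We use a classical fact \cite{ft}: in a planar set with distances at least $a$, every Voronoi cell has area at least $1$, with equality only for the regular hexagon. A cell that reaches distance $2$ from its center has area greater than $1$ already within that distance, by convexity. By compactness, given $\delta_1$, we can choose $\delta$ so that for large $R$ every point that is neither crowded nor regular has $|V_x| \geq 1 + \delta$.

For regular $x$, let $t_i = \sigma(y_i - x) - 1$ and let $\theta_i$ be the angle at $x$ between $y_i$ and $y_{i+1}$. Define
$$ \mathfrak{e}_x^2 = \sum_{i=1}^6 \left( t_i^2 + (\theta_i - \pi/3)^2 \right), \qquad \cD = \sum_{x \text{ regular}} \mathfrak{e}_x^2 + \sum_{x \text{ irregular}} (1 + |V_x|).$$
Let $\Sigma_1$ and $\Sigma_2$ be the sums of all $t_i$ and of all $t_i^2$ over the regular points, and let $m_c$ be the number of crowded points. In gnomonic projection a regular cell is a planar hexagon. With $h_i = |y_i - x|/2$,
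\begin{align*}
|V_x| &= \sum_{i=1}^6 \left( \frac{h_i^2 + h_{i+1}^2}{2} \tan \frac{\theta_i}{2} - \frac{(h_i - h_{i+1})^2}{2 \sin \theta_i} \right) + \cO(R^{-2}) \\
&\geq 1 + \frac16 \sum t_i + c \, \mathfrak{e}_x^2 - C \sum t_i^2 - C R^{-2}.
\end{align*}
Here we used $\sum \theta_i = 2\pi$ and the strict convexity of the tangent. Since $\sum_x (|V_x| - 1) = 0$, we conclude that
\begin{equation} \label{area}
-\Sigma_1 \geq c_{\delta} \cD - C_0 (\Sigma_2 + m_c + 1),
\end{equation}
where $c_\delta>0$ and $C_0$ does not depend on $\delta_1$ or $\delta$. We fix $\delta_1$ so small that always $|t_i| \leq 1/(4C_0)$, and then we fix $\delta$.

Let $\Omega$ consist of the points of regular cells that have distance more than $5$ from all irregular points. The triangles formed by mutual neighbors triangulate $\Omega$, with six almost equilateral triangles at each vertex. On any cap contained in $\Omega$, monodromy therefore yields an orientation-preserving, locally $2$-bi-Lipschitz map $U$ into $\mathbb{C}$ that sends these triangles to the triangles of $\Lambda$. We take $U$ affine on each triangle, after projecting it radially onto the flat triangle with the same vertices. Then $U$ is unique up to $U \mapsto \zeta U + k$ with $\zeta^6 = 1$ and $k \in \Lambda$.

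\begin{lemma} There is an $\alpha_0$ such that, uniformly for $\alpha_0 \leq \alpha \leq \alpha_0 + 1$,
$$E_{\alpha} \geq n (\Theta(\alpha) - 1) + c \cD - C.$$
\end{lemma}
\begin{proof}
Let $m \geq 1$, and let $x$ be a regular point with no irregular point within distance $100m$. Then $B(x, 90m) \subset \Omega$. Each of the six maps $U$ with $U(x) = 0$ has a $2$-Lipschitz right inverse $\phi$ on $\{|z| \leq 40m\}$ with $\phi(0) = x$. It maps the lattice points of this disk injectively into $X$. Let $\mathcal{F}_m$ be the set of all these charts $\phi$, regarded as germs at $0$.

Regular points are separated, so all but $\cO(m^2 \cD)$ points of $X$ occur as centers. For $l \in \Lambda$ with $|l| \leq 5m$, the shift $\phi \mapsto \phi(\cdot + l)$ is injective. It therefore changes $\mathcal{F}_m$ by $\cO(m^2 \cD)$ elements. Put $Z(0) = 0$ and
$$ Z(k) = \frac16 \sum_{\phi \in \mathcal{F}_{\sigma(k)}} \big( \sigma(\phi(k) - \phi(0)) - \sigma(k) \big), \qquad k \in \Lambda \setminus 0.$$
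We claim that
\begin{equation} \label{Z}
Z(k) = \frac{\sigma(k)}{6} \Sigma_1 + \cO\big(4^{\sigma(k)} (\cD + 1)\big).
\end{equation}
This is clear if $\sigma(k) \leq 1$. Let $m = \sigma(k) \geq 3$, and let $v$ be a shortest lattice vector within angle $\pi/6$ of $k$. Then $k - v$ and $k - 2v$ are shorter than $k$. Apply
$$ |p_1 - p_3|^2 + |p_2 - p_4|^2 = \sum_{i \bmod 4} |p_i - p_{i+1}|^2 - |p_1 - p_2 + p_3 - p_4|^2$$
to the points $\phi(0), \phi(k-v), \phi(k), \phi(v)$. The vector in the last term is a sum of $\cO(m)$ second differences of $\phi$ along shortest vectors. Each of these involves only a regular point $x'$ and its neighbors, so it is $\cO(\mathfrak{e}_{x'} + 1/R)$. Summing over $\mathcal{F}_m$ and shifting charts,
$$ Z(k) + Z(k - 2v) = 2Z(k-v) + 2Z(v) + \cO(m^3 (\cD + 1)).$$
The function $\sigma$ satisfies this recursion without error, so \eqref{Z} follows by induction.

Let $A = \pi \alpha a^2$, so that $e^A g_{\alpha} = e^{-A(\sigma - 1)}$. In $e^A E_{\alpha}$ we keep three disjoint families of pairs.
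\begin{itemize}
\item There are $\gtrsim m_c$ short pairs, and each contributes at least $e^{A\delta}$.
\item A regular point and one of its neighbors contribute
$$e^{-At_i} \geq 1 - At_i + \frac{A^2t_i^2}{2 + A|t_i|} \geq 1 - At_i + 2C_0 A t_i^2,$$
provided that $A \geq 8C_0$.
\item For $\sigma(k) \geq 3$, take the pairs $(\phi(0), \phi(k))$ with $\phi \in \mathcal{F}_{\sigma(k)}$, each with weight $1/6$. By convexity they contribute at least
$$e^{-A(\sigma(k) - 1)} \big(n - C \sigma(k)^2 \cD - A Z(k)\big).$$
\end{itemize}
For large $A$, the number $A' = \frac{A}{6} \sum_{k \neq 0} \sigma(k) e^{-A(\sigma(k) - 1)}$ lies in $[A, 2A]$. Adding up and using \eqref{Z}, we get, with constants independent of $A$,
$$ e^A \big(E_{\alpha} - n(\Theta(\alpha) - 1)\big) \geq c \, m_c e^{A\delta} - A' \Sigma_1 + 2C_0 A \Sigma_2 - C(\cD + 1).$$
By \eqref{area}, the right-hand side is at least $\cD - CA$ once $A$ is large.
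\end{proof}

Curvature is used in an essential way only in the next step.

\begin{lemma} For every $X$ we have $\cD + 1 \gtrsim R$.
\end{lemma}
\begin{proof}
We work in an oriented stereographic coordinate on $\mathbb{D} = \{|z| < R\}$. The metric is $\lambda |dz|$ with $\lambda = (1 + |z|^2/4R^2)^{-1}$. Let $\chi$ be a smooth cutoff with bounded gradient that equals $1$ outside a set of area $\cO(\cD)$ and is supported in the part of $\Omega$ at distance more than $20$ from the irregular points.

For $z_0$ in the support of $\chi$, let $\mathfrak{e}(z_0)$ be $1/R$ plus the sum of the $\mathfrak{e}_x$ over the points $x$ within distance $5$. Then $\int \mathfrak{e}^2 \lesssim \cD + 1$. A regular point $x$ and its neighbors are within $\cO(\mathfrak{e}_x + 1/R)$ of a centered regular hexagon, and adjacent hexagons share a triangle. So on the unit disk about $z_0$, the map $U$ is within $\cO(\mathfrak{e}(z_0))$ of a map $b_0 + b_1 z$ with $|b_1| = \lambda(z_0)$. Replace $U$ by its convolution with a fixed mollifier supported in the unit disk. Then
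$$ \big| |\partial U| - \lambda \big| + |\overline{\partial} U| + |\partial^2 U| \lesssim \mathfrak{e}.$$
The function $q = \chi (\partial U)^6$ does not depend on the local choice of $U$. Neither do
\begin{align*}
a_1 &= 6 \chi (\partial U)^5 \, \overline{\partial} U, \\
a_2 &= (\overline{\partial} \chi) (\partial U)^6 - 6 (\partial \chi) (\partial U)^5 \, \overline{\partial} U - 30 \chi (\partial U)^4 \, \partial^2 U \, \overline{\partial} U.
\end{align*}
On $\mathbb{D}$ we have $\overline{\partial} q = \partial a_1 + a_2$ and $\|a_1\|_{L^2}^2 + \|a_2\|_{L^1} \lesssim \cD + 1$.

Let $\mathcal{C}$ be convolution with $1/(\pi z)$, so that $\overline{\partial} \mathcal{C}$ is the identity and $\partial \mathcal{C}$ is an isometry of $L^2$. Then
$$ h = q - \partial \mathcal{C}(1_{\mathbb{D}} a_1) - \mathcal{C}(1_{\mathbb{D}} a_2)$$
is holomorphic in $\mathbb{D}$, and
$$ \big\| |h| - \lambda^6 \big\|_{L^1(\mathbb{D})} \lesssim \big\| |q| - \lambda^6 \big\|_{L^1(\mathbb{D})} + R \|a_1\|_{L^2} + R \|a_2\|_{L^1} \lesssim R (\cD + 1).$$
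Since $|h|$ is subharmonic, its mean over $\mathbb{D}/2$ is at most its mean over $\mathbb{D}$. The mean of $\lambda^6$ over $\mathbb{D}/2$ exceeds its mean over $\mathbb{D}$ by a positive absolute constant. Therefore $R^2 \lesssim R(\cD + 1)$.
\end{proof}

\subsection{Finishing the lower bound} Put
$$ \mathcal{G}(\alpha) = E_{\alpha} - n \left( \Theta(\alpha) - 1 - \alpha^{-1} e^{-\alpha n} \right).$$
For $s>2$, termwise integration gives
\begin{equation} \label{mellin}
\sum_{x \neq y} |x-y|^{-s} - nW_s = \frac{\pi^{s/2}}{\Gamma(s/2)} \int_0^{\infty} \mathcal{G}(\alpha) \alpha^{s/2 - 1} d\alpha.
\end{equation}
For fixed $X$, the function $\mathcal{G}$ is $\cO(\alpha)$ at $0$ and decays exponentially at infinity. So \eqref{mellin} extends analytically to all $s>-2$. Differentiating at $s=0$ gives the logarithmic version, with prefactor $1/2$. For $s \neq 0$ the prefactor has the sign of $s$. It therefore suffices to show that the integral is $\gtrsim R$, and we may assume that it is at most $n$.

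We have $E_{\alpha} \geq 0$. Since $g_{\alpha}$ is positive definite, also $E_{\alpha} + n \geq n \int_S g_{\alpha}(x-y) dy = n(1 - e^{-\alpha n})/\alpha$. Hence
\begin{equation} \label{trivial}
\mathcal{G}(\alpha) \geq -n \min\left( \Theta(\alpha) - 1, \Theta(\alpha) - 1/\alpha \right) \geq -Cn e^{-c(\alpha + 1/\alpha)}.
\end{equation}
It follows that $\int_1^2 E_{\alpha} d\alpha \lesssim n$, so the hypothesis of Lemma 4 holds. Outside $[(\log R)^{-2}, (\log R)^2]$ we use \eqref{trivial}. On $[\alpha_0, \alpha_0 + 1]$ we use Lemmas 5 and 6, and for the remaining $\alpha$ we use Lemma 4. Altogether,
$$ \int_0^{\infty} \mathcal{G}(\alpha) \alpha^{s/2-1} d\alpha \geq cR - C R^{2/3} (\log R)^{C} \gtrsim R.$$
This proves the lower bounds in Theorems 1 and 2. \qed

\begin{thebibliography}{99}

\bibitem{ali} K. Alishahi and M. Zamani, The spherical ensemble and uniform distribution of points on the sphere, Electron. J. Probab. 20 (2015).

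\bibitem{as} N. Alon and J. Spencer, The Probabilistic Method, Wiley.

\bibitem{bs} L. B\'etermin and E. Sandier, Renormalized energy and asymptotic expansion of optimal logarithmic energy on the sphere, Constr. Approx. 47 (2018).

\bibitem{boro} S. Borodachov, D. Hardin and E. Saff, Discrete Energy on Rectifiable Sets, Springer, 2019.

\bibitem{bnt} M. Bowick, D. Nelson and A. Travesset, Interacting topological defects on frozen topographies, Phys. Rev. B 62 (2000).

\bibitem{bhs} J. Brauchart, D. Hardin and E. Saff, The next-order term for optimal Riesz and logarithmic energy asymptotics on the sphere, Contemp. Math. 578 (2012).

\bibitem{calef} M. Calef, W. Griffiths, A. Schulz, C. Fichtl and D. Hardin, Observed asymptotic differences in energies of stable and minimal point configurations on $\mathbb{S}^2$ and the role of defects, arXiv:1307.0409.

\bibitem{cheng} Q. Cheng, The Abrikosov ratio in the lowest Landau level: sharp values, rigidity, and stability, arXiv:2612.12459.

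\bibitem{cdc} H. Cohn and M. de Courcy-Ireland, The Gaussian core model in high dimensions, Duke Math. J. 167 (2018).

\bibitem{ck} H. Cohn and A. Kumar, Universally optimal distribution of points on spheres, J. Amer. Math. Soc. 20 (2007).

\bibitem{de} V. de la Torre and J. Marzo, Expected energy of zeros of elliptic polynomials, Constr. Approx.

\bibitem{ft} L. Fejes T\'oth, Lagerungen in der Ebene, auf der Kugel und im Raum, Springer, 1953.

\bibitem{habicht} W. Habicht and B. L. van der Waerden, Lagerung von Punkten auf der Kugel, Math. Ann. 123 (1951).

\bibitem{hkl} R. Hardt, D. Kinderlehrer and F.-H. Lin, Stable defects of minimizers of constrained variational principles, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988).

\bibitem{kabra} R. Kabra et al., A linear-time construction on $\mathbb{S}^2$ achieving a sublinear energy gap on Smale's seventh problem, arXiv:2611.15783.

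\bibitem{km} Y.-H. Kim and E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, Math. Ann. 354 (2012).

\bibitem{ks} A. Kuijlaars and E. Saff, Asymptotics for minimal discrete energy on the sphere, Trans. Amer. Math. Soc. 350 (1998).

\bibitem{lo} P. R. L\'opez-G\'omez, Riesz 2-energy of the Diamond ensemble, arXiv:2606.25938.

\bibitem{ms} C. B. Muratov and T. M. Simon, Wigner crystallization in the plane, arXiv:2612.00414.

\bibitem{oai1} OpenAI, An atomic certificate for triangular-lattice universal optimality, preprint and Lean files, September 2026, github.com/openai/math.

\bibitem{oai2} OpenAI, Universal optimality of the triangular lattice, preprint, September 2026, github.com/openai/math.

\bibitem{oai3} OpenAI, Triangular minimality for planar Coulomb renormalized energy, preprint, September 2026, github.com/openai/math.

\bibitem{ps} M. Petrache and S. Serfaty, Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture, Proc. Amer. Math. Soc. 148 (2020).

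\bibitem{rs} W. T. Read and W. Shockley, Dislocation models of crystal grain boundaries, Phys. Rev. 78 (1950).

\bibitem{stein} S. Steinerberger, A set of points on the sphere with small Riesz energy, arXiv:2607.08049.

\bibitem{theil} F. Theil, A proof of crystallization in two dimensions, Comm. Math. Phys. 262 (2006).

\end{thebibliography}

\end{document}
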